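\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\on}{\mathbin{\llcorner}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Fillvol}{Fillvol}
\DeclareMathOperator{\EI}{EI}
\DeclareMathOperator{\LC}{LC}

\title{Uniform rectifiability of fillings in metric spaces}
\author{Claude}
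\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be an integral $k$-current in an arbitrary complete metric space. We show that the absolute filling volume of $\partial T$ exceeds by at most $\eps$ the mass which $T$ puts on a bounded number of uniformly bilipschitz copies of subsets of $\R^k$. The bounds depend only on $k$, $\eps$, and the mass, boundary mass and diameter of $T$. We deduce that boundedly many such sets cover nearly all of any quasiminimizing current in a quasiconvex space of finite Nagata dimension with Euclidean isoperimetric inequalities. We also obtain an analog of the David--Semmes theorem for quasiminimizers of bounded density, in which no dimension bound on the ambient space is needed. In Banach spaces such quasiminimizers contain big pieces of Lipschitz graphs, with constants independent of the space.
\end{abstract}

\maketitle

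\section{Introduction}

\subsection{Overview}

Isoperimetric inequalities control the size of an efficient filling of a cycle. This article is concerned with its shape. In the theory of Ambrosio and Kirchheim \cite{AK}, an integral $k$-current in a metric space is concentrated on countably many bilipschitz images of subsets of $\R^k$. Neither the number of these pieces nor their distortion can be estimated in terms of mass. For example, a cycle of unit mass may consist of many tiny spheres at mutual distance one. We will see that the part of a current which escapes such estimates does not contribute to filling volume.

Rectifiability with bounds is the subject of the theory of uniform rectifiability \cite{DS93}. In Euclidean space, David and Semmes \cite{DS00} proved that quasiminimal sets of any codimension are uniformly rectifiable and contain big pieces of Lipschitz graphs. They used this to find large bilipschitz pieces in topologically nondegenerate sets of bounded measure; see also \cite{Dav,Jon,JKV}. Uniform rectifiability obtained from quasiminimality is also central to Young's work \cite{You} on fillings of multiples of a cycle. The arguments in \cite{DS00,You} use Federer--Fleming projections in $\R^n$, and their constants depend on $n$.

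For metric spaces, G.~C.~David \cite{GCD} proved that Ahlfors regular, linearly locally contractible, oriented manifolds are locally uniformly rectifiable. Basso, Marti and Wenger \cite{BMW} studied the rectifiability of metric manifolds by means of currents, and Bate, Hyde and Schul \cite{BHS} developed the general theory of uniformly rectifiable metric spaces. Minimizing currents in Hilbert spaces are partially regular by \cite{ADS}. That result relies on the monotonicity formula, which is already unavailable for anisotropic integrands in $\R^n$; compare \cite{All}.

We prove a quantitative rectifiability theorem for all integral currents in all complete metric spaces. Combining it with the theorem of Basso, Wenger and Young \cite{BWY} on undistorted fillings, we obtain regularity results for quasiminimizing currents of every dimension and codimension.

\subsection{Rectifiable parts of fillings and first applications}

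Let $X$ be a complete metric space and let $\bI_k(X)$ be the group of integral $k$-currents in $X$. We write $\|T\|$ for the mass measure of $T\in\bI_k(X)$ and $\mass(T)$ for its mass. The filling volume $\Fillvol_X(S)$ of a cycle $S$ is the infimal mass of an integral current in $X$ with boundary $S$. The \emph{absolute filling volume} $\Fillvol_\infty(S)$ is the infimum of $\Fillvol_Y(S)$ over all complete metric spaces $Y\supset X$; see \cite{Gro,BWY}.

We call a Borel set $K\subset\spt T$ an \emph{$L$-rectifiable part} of $T$ if
\begin{enumerate}
\item $K$ is the union of at most $L$ Borel sets, each of which admits an $L$-bilipschitz embedding into $\R^k$;
\item $\|T\|\on K\le L\,\Haus^k$.
\end{enumerate}
The second condition bounds the multiplicity of $T$ on $K$. Our main result is the following.

\begin{theorem}\label{thm:main}
For all $k\ge1$ and $\Lambda,\eps>0$ there is $L\ge 1$ with the following property. Let $X$ be a complete metric space, and let $T\in\bI_k(X)$ and $r>0$ satisfy
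\[
\diam(\spt T)\le r\quad\text{and}\quad \mass(T)+r\,\mass(\partial T)\le\Lambda r^k .
\]
Then $T$ has an $L$-rectifiable part $K$ such that
\[
\Fillvol_\infty(\partial T)\le\|T\|(K)+\eps r^k .
\]
\end{theorem}

There is no hypothesis on $X$, and none on the density, the dimension or the topology of $\spt T$. The factor in front of $\|T\|(K)$ is one. Thus, if $T$ is a minimal filling in the sense that $\mass(T)=\Fillvol_\infty(\partial T)$, then all but $\eps r^k$ of its mass lies in $K$.

We derive Theorem~\ref{thm:main} from a refinement of the lower semicontinuity of mass. It says that the mass which survives in a weak limit is already rectifiable, with uniform bounds, along the sequence.

\begin{theorem}\label{thm:limit}
Let $X$ be a complete metric space and $k\ge1$. Suppose that $T_j\in\bI_k(X)$ converge weakly to $T\in\bI_k(X)$ and that
\[
\sup_j\,\bigl[\mass(T_j)+\mass(\partial T_j)+\diam(\spt T_j)\bigr]<\infty .
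\]
Then for every $\eps>0$ there is $L\ge1$ such that, for all large $j$, the current $T_j$ has an $L$-rectifiable part $K_j$ with $\|T_j\|(K_j)\ge\mass(T)-\eps$.
\end{theorem}

For example, let $M_j$ be closed connected oriented Riemannian $k$-manifolds of bounded diameter which converge in the intrinsic flat sense \cite{SW}, and whose volumes converge to the mass of the limit. This convergence can be realized in a single complete metric space \cite[Theorem 4.2]{SW}. Hence, for large $j$, the manifold $M_j$ is covered up to volume $\eps$ by $L$ sets which are $L$-bilipschitz to subsets of $\R^k$, with $L$ independent of $j$. No curvature bound is involved.

Both theorems rest on Theorem~\ref{thm:sections} below. It constructs Lipschitz right inverses for an arbitrary Lipschitz map from an integral current to $\R^k$, with bounds that are polynomial in $\Lambda/\eps$.

\subsection{Regularity of quasiminimizers}

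Let $k\ge2$, $Q\ge1$ and $T\in\bI_k(X)$, and let $U\subset X\setminus\spt\partial T$ be open. We say that $T$ is \emph{$Q$-quasiminimizing in $U$} if
\begin{equation}\label{eq:qm}
\mass\bigl(T\on B(z,s)\bigr)\le Q\,\Fillvol_X\bigl(\partial(T\on B(z,s))\bigr)
\end{equation}
for every $z\in U\cap\spt T$ and almost every $s>0$ with $B(z,s)\subset U$. Here $B(z,s)$ is the closed ball, and $U(z,s)$ will denote the open one. If \eqref{eq:qm} holds with $\Fillvol_\infty$ in place of $\Fillvol_X$, then $T$ is \emph{absolutely} $Q$-quasiminimizing in $U$. Mass minimizers are quasiminimizing, and they remain so after a bilipschitz change of the metric. A large scale version of this notion underlies the work of Kleiner and Lang \cite{KL} on higher rank hyperbolicity.

The conditions $(\EI_{k-1})$ and $(\LC_{k-1})$ in the next theorem stand for Euclidean isoperimetric inequalities and Lipschitz connectedness up to dimension $k-1$; see Section~\ref{sec:prelim}.

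\begin{theorem}\label{thm:qm}
Let $X$ be a complete metric space and $k\ge 2$. Let $T\in\bI_k(X)$ satisfy $\|T\|(U(x,2r))\le\Lambda r^k$, and suppose that one of the following holds:
\begin{enumerate}
\item $T$ is absolutely $Q$-quasiminimizing in $U(x,2r)$;
\item $T$ is $Q$-quasiminimizing in $U(x,2r)$, the space $X$ is quasiconvex and has $(\EI_{k-1})$ or $(\LC_{k-1})$, and $\spt T\cap U(x,2r)$ has finite Nagata dimension.
\end{enumerate}
Then for every $\eps>0$ there is an $L$-rectifiable part $K$ of $T$ with
\[
\|T\|\bigl(B(x,r)\setminus K\bigr)\le\eps r^k .
\]
The constant $L$ depends only on $k,Q,\Lambda,\eps$ and, in the second case, on the constants implicit in the hypotheses.
\end{theorem}

The first case covers all quasiminimizers in injective spaces such as $\ell_\infty$. The second covers all quasiminimizers in finite-dimensional normed spaces and, for $k\le n$, in the sub-Riemannian Heisenberg group $\mathbb{H}^n$. Notice that the mass bound is imposed on one ball only. When it holds at all scales, the dimension hypothesis can be dropped.

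\begin{corollary}\label{cor:UR}
Let $X$ be a complete quasiconvex metric space with $(\EI_{k-1})$, where $k\ge2$. Let $T\in\bI_k(X)$ be $Q$-quasiminimizing in $X\setminus\spt\partial T$, and suppose that
\begin{equation}\label{eq:upper}
\|T\|(B(z,s))\le\Lambda s^k\quad\text{for all $z\in\spt T$ and $0<s<d(z,\spt\partial T)$.}
\end{equation}
Then $\spt T$ is uniformly rectifiable away from $\spt\partial T$. Precisely, if $x\in\spt T$ and $0<10r<d(x,\spt\partial T)$, then
\[
C^{-1}r^k\le\Haus^k(\spt T\cap B(x,r))\le Cr^k,
\]
and $\spt T\cap B(x,r)$ contains a set of measure at least $C^{-1}r^k$ which is $C$-bilipschitz to a subset of $\R^k$. Here $C$ depends only on $k,Q,\Lambda$ and the quasiconvexity and isoperimetric constants of $X$.
\end{corollary}

Large discs in the hyperbolic plane show that \eqref{eq:upper} cannot be omitted. In Banach spaces the bilipschitz map can be taken to be linear.

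\begin{theorem}\label{thm:graphs}
For all $k\ge2$ and $Q,\Lambda\ge1$ there is $L\ge1$ with the following property. Let $X$ be a Banach space and let $T\in\bI_k(X)$ be $Q$-quasiminimizing in $U(x,r)$, where $x\in\spt T$ and $\|T\|(U(x,r))\le\Lambda r^k$. Then there are a Borel set $K\subset\spt T\cap U(x,r)$ with $\Haus^k(K)\ge r^k/L$ and a linear map $\ell\colon X\to\R^k$ of norm at most $\sqrt k$ which is $L$-bilipschitz on $K$.
\end{theorem}

If $X$ is Euclidean or a Hilbert space, then $K$ lies on a Lipschitz graph over $(\ker\ell)^\perp$. This is the type of conclusion reached in \cite{DS00}, now with constants independent of the ambient dimension.

These results have limits. They do not give manifold regularity, and they do not decide whether mass minimizers in Banach spaces satisfy \eqref{eq:upper}. The constants in the statements above come from compactness arguments and, unlike those in Theorem~\ref{thm:sections}, are not explicit. We also do not address the questions raised in \cite{BWY} about spaces of infinite Nagata dimension.

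\subsection{Outlines of proof}

Slicing $T$ by a Lipschitz map $\pi\colon X\to\R^k$ gives integral $0$-currents $T_y$. The function $y\mapsto T_y$ has bounded variation, so it is Lipschitz for the flat norm wherever a maximal function is bounded. This idea is due to Jerrard--Soner \cite{JS} and Ambrosio--Kirchheim \cite[Section 7]{AK}. De Lellis and Spadaro \cite{DLS} used it to approximate currents of small excess by multivalued Lipschitz graphs.

In our setting there is no small excess, and points of opposite sign may appear and annihilate at all scales. We therefore group the points of the slices into clusters, scale by scale, and follow only clusters of nonzero total weight. The choices made over neighboring cubes of a grid can conflict only at a scale which occurs as a distance between two points of a slice. Each slice has boundedly many such scales, so one of boundedly many shifted grids avoids all conflicts. This gives Theorem~\ref{thm:sections}. Theorem~\ref{thm:limit} follows, and Wenger's compactness theorem \cite{Wen11} then yields Theorem~\ref{thm:main}.

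For Theorem~\ref{thm:qm}, the results of \cite{BWY} reduce the second case to the first. In the first case, Theorem~\ref{thm:main} captures a fraction of the mass of any ball. This fraction is independent of the density of the ball, although the bilipschitz constants are not. A stopping time argument finds balls of controlled density in which little mass has been captured so far. We join the new pieces in these balls into boundedly many bilipschitz pieces and repeat.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:selection} contains the selection argument, which is purely combinatorial. Theorems~\ref{thm:main} and \ref{thm:limit} are proved in Section~\ref{sec:main}, Theorem~\ref{thm:qm} and its corollary in Section~\ref{sec:qm}, and Theorem~\ref{thm:graphs} in Section~\ref{sec:graphs}.

\section{Preliminaries}\label{sec:prelim}

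\subsection{Notation and definitions}

We write $\Leb^k$ for Lebesgue measure and $\Haus^k$ for Hausdorff measure. A metric space is quasiconvex if any two points are joined by a curve whose length is at most a fixed multiple of their distance. It has Nagata dimension at most $n$ with constant $c$ if, for each $s>0$, it has a cover by sets of diameter at most $cs$ such that no set of diameter at most $s$ meets more than $n+1$ of them. This property passes to subsets. A doubling space has it with $n$ and $c$ controlled by the doubling constant \cite[Lemma 2.3]{LS}.

A complete metric space $X$ has $(\EI_m)$ if there is $D$ such that $\Fillvol_X(S)\le D\,\mass(S)^{(i+1)/i}$ for all cycles $S\in\bI_i(X)$ with $1\le i\le m$. It has $(\LC_m)$ if there is $c$ such that $\lambda$-Lipschitz maps $S^i\to X$ with $0\le i\le m$ have $c\lambda$-Lipschitz extensions to the unit ball. Banach spaces have $(\EI_m)$ with a constant depending only on $m$ \cite{Wen05}. Since $\ell_\infty(X)$ is injective, $\Fillvol_\infty$ equals the filling volume in $\ell_\infty(X)\supset X$.

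Borel subsets of an $L$-rectifiable part $K$ of $T$ are again $L$-rectifiable parts, and
\begin{equation}\label{eq:growth}
\|T\|(K\cap B(z,s))\le C(k,L)\,s^k\quad\text{for all $z\in X$ and $s>0$.}
\end{equation}

\subsection{Currents and slices}

We use the theory of \cite{AK}, including its set-theoretic convention which makes mass measures tight and their supports separable. An element $s\in\bI_0(X)$ is a finite integer combination of Dirac measures, and $s(A)$ denotes the total weight of $A\subset X$.

Call $\pi=(\pi_1,\dots,\pi_k)\colon X\to\R^k$ \emph{admissible} if each $\pi_i$ is $1$-Lipschitz, and write $T(g,\pi)$ for $T(g,\pi_1,\dots,\pi_k)$. Let $\mathcal B$ be the set of $1$-Lipschitz functions $X\to[-1,1]$.

If $T\in\bI_k(X)$ and $\pi$ is admissible, then for almost every $y\in\R^k$ the slice $T_y=\langle T,\pi,y\rangle$ belongs to $\bI_0(X)$ and is supported in $\spt T\cap\pi^{-1}(y)$. Moreover,
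\begin{equation}\label{eq:slices}
\int T_y(g)\,\psi(y)\,dy=T(g\cdot\psi\circ\pi,\pi)\quad\text{and}\quad\int\|T_y\|\,dy\le\|T\|
\end{equation}
for $g\in\mathcal B$ and $\psi\in C_c(\R^k)$; see \cite[Theorems 5.6 and 5.7]{AK}. By the same theorems, for almost every $s<d(z,\spt\partial T)$ the current $T\on B(z,s)$ is integral and
\begin{equation}\label{eq:coarea}
\mass\bigl(\partial(T\on B(z,s))\bigr)\le\frac{d}{ds}\|T\|(B(z,s)).
\end{equation}

\subsection{Compactness and undistorted fillings}

We need the following three theorems.

\begin{theorem}[{\cite[Theorem 1.2]{Wen11}}]\label{thm:compact}
Let $X_j$ be complete metric spaces and let $T_j\in\bI_k(X_j)$ have uniformly bounded mass, boundary mass and diameter of support. After passing to a subsequence, the $X_j$ embed isometrically into one complete metric space $Z$ in such a way that $T_j=T+R_j+\partial V_j$, where $T,R_j\in\bI_k(Z)$, $V_j\in\bI_{k+1}(Z)$ and $\mass(R_j)+\mass(V_j)\to0$.
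\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{Wen07}}]\label{thm:flat}
Let $Y$ be a Banach space and $m\ge1$. If cycles $S_j\in\bI_m(Y)$ of uniformly bounded mass converge weakly to zero, then $\Fillvol_Y(S_j)\to0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5.1]{BWY}}]\label{thm:BWY}
Let $X$ be complete and quasiconvex with $(\EI_m)$ or $(\LC_m)$, and let $Z\subset X$ be closed, bounded and of finite Nagata dimension. Then every cycle $S\in\bI_m(X)$ supported in $Z$ satisfies
\[
\Fillvol_X(S)\le C\,\Fillvol_\infty(S),
\]
where $C$ depends only on $m$, the constants of $X$, and the Nagata dimension and constant of $Z$.
\end{theorem}

The statement in \cite{BWY} concerns fillings which stay within bounded distance of $Z$. This is no restriction, because closed balls in $\ell_\infty(X)$ are $1$-Lipschitz retracts.

\section{Lipschitz selections for families of $0$-currents}\label{sec:selection}

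The \emph{$t$-components} of a finite set $A\subset X$ are the classes of the equivalence relation on $A$ generated by $d(p,p')\le t$. Distinct $t$-components are at distance greater than $t$, and each has diameter at most $(\#A-1)t$.

\begin{definition}
Let $E\subset\R^k$ and $\lambda>0$. A family $(s_y)_{y\in E}$ in $\bI_0(X)$ is \emph{$\lambda$-coherent} if $s_y(C)=s_{y'}(C)$ whenever $y,y'\in E$, $t\ge\lambda|y-y'|$, and $C$ is a $t$-component of $\spt s_y\cup\spt s_{y'}$.
\end{definition}

\begin{proposition}\label{prop:selection}
Let $q\ge1$ be an integer and put $b=kq^2+1$. Let $y_0\in E\subset[0,\rho]^k$, and let $(s_y)_{y\in E}$ be $\lambda$-coherent with $\mass(s_y)\le q$ for all $y$. Then there are relatively closed sets $E_0,\dots,E_{b-1}$ covering $E$, an integer $0\le n\le q$, and maps $\sigma_{a,l}\colon E\to X$, where $0\le a<b$ and $1\le l\le n$, such that for every $a$:
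\begin{enumerate}
\item $\sum_l\delta_{\sigma_{a,l}(y)}\le\|s_y\|$ for all $y\in E$;
\item for all $y\in E$ and $g\in\mathcal B$,
\[
|s_{y_0}(g)|\le\sum_l|g(\sigma_{a,l}(y))|+100\sqrt k\,b^3\lambda\rho;
\]
\item each $\sigma_{a,l}$ is $10^3\sqrt k\,b^4\lambda$-Lipschitz on $E_a$.
\end{enumerate}
\end{proposition}

The proof takes up the rest of this section. Put $\beta=2b+1$ and, for $j\ge0$,
\[
r_j=2\rho\beta^{-j},\qquad h_j=2\sqrt k\,\lambda r_j,\qquad t_j=\beta h_j,\qquad \Delta_j=(q+3)t_j .
\]
Notice that $t_{j+1}=h_j$, $2q<\beta\le3b$ and $q+3\le4b$.

\subsection{Grids and clusters}

We use a variant of the familiar one-third trick. For $0\le a<b$, the \emph{cubes of level $j$} of the $a$-th grid are the sets
\[
-\frac{a\rho}{b}(1,\dots,1)+r_j\bigl(v+[0,1)^k\bigr),\qquad v\in\Z^k .
\]
They are nested, and one cube of level $0$ contains $[0,\rho]^k$. Let $H^a_j$ be the union of their boundaries. Since $\beta\equiv1$ modulo $2b$,
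\[
\frac{a\rho}{b}=\frac{a\beta^jr_j}{2b}\equiv\frac{ar_j}{2b}\pmod{r_j}.
\]
Parallel hyperplanes of level $j$ from different grids are therefore at least $r_j/(2b)$ apart. Consequently, for every $y$ and $j$,
\begin{equation}\label{eq:shifts}
d(y,H^a_j)<\frac{r_j}{4b}\quad\text{for at most $k$ values of $a$.}
\end{equation}

Fix $a$. In each cube $D$ meeting $E$ choose a point $y_D\in D\cap E$, taking $y_D=y_0$ at level $0$. If $D$ has level $j$, the \emph{clusters} of $D$ are the $t_j$-components of $\spt s_{y_D}$. The \emph{weight} of a cluster $C$ is $w(C)=s_{y_D}(C)$. Its closed neighborhood $\widehat C=B(C,2t_j)$ satisfies
\begin{equation}\label{eq:hat}
\diam\widehat C\le\Delta_j .
\end{equation}

Suppose that $y\in E$ and $|y-y_D|\le2\sqrt k\,r_j$. Let $W$ be the union of those $h_j$-components of $\spt s_y\cup\spt s_{y_D}$ which meet $C$, and set $C[y]=W\cap\spt s_y$. These components have diameter at most $(2q-1)h_j<t_j$, so none of them meets another cluster of $D$. This observation and coherence give:
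\begin{itemize}
\item[(a)] the sets $C[y]$ belonging to distinct clusters of $D$ are disjoint;
\item[(b)] $s_y(C[y])=w(C)$;
\item[(c)] $C[y]$ is a union of $h_j$-components of $\spt s_y$, and $C[y]\subset B(C,t_j)$.
\end{itemize}

\subsection{Construction of the selections}

Place $|w(C)|$ tokens on each cluster $C$ of the cube of level $0$, and number them $1,\dots,n$. The number $n\le q$ does not depend on $a$. By induction on the level we assign, for every cube $D$ meeting $E$, each token to one cluster of $D$, in such a way that a cluster $C$ holds at most $|w(C)|$ tokens.

Suppose this has been done for a cube $D$ of level $j$, and let $D'\subset D$ be a cube of level $j+1$ meeting $E$. Since $t_{j+1}=h_j$, property (c) shows that, for each cluster $C$ of $D$, the set $C[y_{D'}]$ is a union of clusters $C'$ of $D'$. By (b) they satisfy $\sum|w(C')|\ge|w(C)|$. We can thus distribute the tokens of $C$ among them without exceeding their capacities. By (a), no cluster of $D'$ receives tokens from two clusters of $D$. This completes the induction.

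Now let $y\in E$ and fix a token $l$. Let $C_j$ be the cluster holding $l$ for the cube of level $j$ which contains $y$. As $w(C_j)\ne0$, the set $C_j[y]$ is nonempty. By (c) and $\sum_{i\ge j}t_i\le2t_j$,
\[
C_i[y]\subset\widehat{C}_j\quad\text{for all $i\ge j$.}
\]
Since $\Delta_j\to0$ and $\spt s_y$ is finite, there is a point $p$ with $C_i[y]=\{p\}$ for all large $i$. We define $\sigma_{a,l}(y)=p$. Then $\sigma_{a,l}(y)\in\widehat C_j$ for all $j$. In particular,
\begin{equation}\label{eq:samecube}
d(\sigma_{a,l}(y),\sigma_{a,l}(y'))\le\Delta_j\quad\text{if $y,y'$ lie in the same cube of level $j$.}
\end{equation}

By (a), all tokens $l$ with $\sigma_{a,l}(y)=p$ lie on the same cluster once the level is large. By (b), this cluster has weight $s_y(\{p\})$. This proves property (1).

To prove (2), choose a point $p_C$ in each cluster $C$ of level $0$. Using \eqref{eq:hat} twice, we get
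\[
|s_{y_0}(g)|\le\sum_C|w(C)|\,|g(p_C)|+q\Delta_0\le\sum_l|g(\sigma_{a,l}(y))|+2q\Delta_0 .
\]
Since $\Delta_0\le48\sqrt k\,b^2\lambda\rho$, property (2) follows.

\subsection{The Lipschitz estimate}

Call a level $m\ge1$ \emph{critical} for $y\in E$ if two points of $\spt s_y$ have distance in the open interval $(2\Delta_m,3\Delta_{m-1})$. A real number lies in at most two of these intervals, so $y$ has at most $q^2$ critical levels. Define
\[
E_a=\Bigl\{y\in E:\ d(y,H^a_m)\ge\frac{r_m}{4b}\ \text{ for every level $m$ critical for $y$}\Bigr\}.
\]
By \eqref{eq:shifts}, a given $y$ is missing from at most $kq^2<b$ of these sets. Hence they cover $E$.

If $p\in\spt s_y$ and $y'\in E$ is close enough to $y$, then the $\lambda|y-y'|$-component of $p$ in $\spt s_y\cup\spt s_{y'}$ contains no other point of $\spt s_y$. By coherence it contains a point of $\spt s_{y'}$, and this point is within $2q\lambda|y-y'|$ of $p$. A level which is critical for $y$ is therefore critical for all nearby $y'$. It follows that $E_a$ is relatively closed.

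It remains to prove (3). Write $\sigma=\sigma_{a,l}$, let $y,y'\in E_a$ be distinct, and put $p=\sigma(y)$. Let $i\ge0$ be the largest integer with $|y-y'|\le\sqrt k\,r_i$. Then
\begin{equation}\label{eq:Deltai}
\Delta_i=2(q+3)\beta^2\lambda\sqrt k\,r_{i+1}\le72\,b^3\lambda\,|y-y'| .
\end{equation}
Let $D$ be the cube of level $i$ containing $y'$, and let $C$ be its cluster holding the token $l$. Since $|y-y_D|\le2\sqrt k\,r_i$, the set $C[y]$ is defined, and it is nonempty by (b). Choose $p'\in C[y]\subset\spt s_y$. Both $p'$ and $\sigma(y')$ lie in $\widehat C$, so
\begin{equation}\label{eq:pprime}
d(p',\sigma(y'))\le\Delta_i .
\end{equation}
If $d(p,p')\le2\Delta_i$, then $d(\sigma(y),\sigma(y'))\le3\Delta_i$, and we are done by \eqref{eq:Deltai}.

Suppose that $d(p,p')>2\Delta_i$. By \eqref{eq:samecube} and \eqref{eq:pprime} we have $d(p,p')\le2\Delta_0$. Thus there is $1\le m\le i$ with
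\[
2\Delta_m<d(p,p')\le2\Delta_{m-1}.
\]
The level $m$ is critical for $y$. Furthermore, $y$ and $y'$ lie in different cubes of level $m$, since otherwise $d(p,p')\le\Delta_m+\Delta_i\le2\Delta_m$. The definition of $E_a$ now gives $|y-y'|\ge r_m/(4b)$, and hence
\[
d(p,p')\le4(q+3)\beta^2\lambda\sqrt k\,r_m\le576\sqrt k\,b^4\lambda\,|y-y'| .
\]
Together with \eqref{eq:Deltai} and \eqref{eq:pprime} this proves (3), and with it Proposition~\ref{prop:selection}. \qed

\section{Proof of Theorem~\ref{thm:main} and refinements}\label{sec:main}

\subsection{Lipschitz sections with polynomial bounds}

By the definition of mass, $|T(g,\pi)|\le\int|g|\,d\|T\|$ for admissible $\pi$. The next theorem replaces $\|T\|$ in this inequality by a smaller measure carried by boundedly many Lipschitz sections of $\pi$. It is an analog for currents of Jones' bilipschitz decomposition \cite{Jon}. Here the discarded part is negligible because it cancels, whereas in \cite{Jon} it has small image.

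\begin{theorem}\label{thm:sections}
Let $k\ge1$, $\Lambda\ge1$ and $0<\eps\le1$. Let $X$ be a complete metric space, let $T\in\bI_k(X)$ satisfy $\diam(\spt T)\le1$ and $\mass(T)+\mass(\partial T)\le\Lambda$, and let $\pi\colon X\to\R^k$ be admissible. Then there are at most $L$ Borel sets $A_i\subset\R^k$ and $L$-Lipschitz maps $\sigma_i\colon A_i\to\spt T$ with $\pi\circ\sigma_i=\mathrm{id}$ such that the measure $\nu=\sum_i\sigma_{i\#}(\Leb^k\on A_i)$ satisfies
\[
\nu\le\|T\|\qquad\text{and}\qquad|T(g,\pi)|\le\int|g|\,d\nu+\eps\quad\text{for all $g\in\mathcal B$.}
\]
One can take $L=(2\Lambda/\eps)^{\kappa}$, where $\kappa$ depends only on $k$.
\end{theorem}

\begin{proof}
In this proof $C\ge1$ is a sufficiently large constant depending only on $k$. After a translation, $\pi(\spt T)\subset I=[0,1]^k$. Put $\mu=\pi_\#(\|T\|+\|\partial T\|)$, and for $g\in\mathcal B$ put $u_g(y)=T_y(g)$. This function is integrable and vanishes almost everywhere outside $I$.

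We first recall the estimate from \cite[Section 7]{AK}. Let $\psi\in C_c^\infty(\R^k)$, and let $\hat\pi$ be $\pi$ with its $i$-th component omitted. By \eqref{eq:slices} and the chain and product rules \cite[Theorem 3.5]{AK},
\[
\Bigl|\int u_g\,\partial_i\psi\,dy\Bigr|=|T(g,\psi\circ\pi,\hat\pi)|
=\bigl|\partial T(g\cdot\psi\circ\pi,\hat\pi)-T(\psi\circ\pi,g,\hat\pi)\bigr|\le\int|\psi|\,d\mu .
\]
Thus $u_g$ has bounded variation and $|Du_g|\le k\mu$. The Sobolev and H\"older inequalities give
\begin{equation}\label{eq:equi}
\int_A|u_g|\,dy\le C\Lambda\,\Leb^k(A)^{1/k}
\end{equation}
for all Borel sets $A$. If $\mu^*$ denotes the Hardy--Littlewood maximal function of $\mu$, the standard pointwise inequality for such functions gives
\begin{equation}\label{eq:pointwise}
|u_g(y)-u_g(y')|\le C\bigl(\mu^*(y)+\mu^*(y')\bigr)|y-y'|
\end{equation}
for $y,y'$ outside a null set. As $\spt T$ is separable, a countable subset of $\mathcal B$ is dense for pointwise convergence on $\spt T$. The null set can therefore be chosen independently of $g$.

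Let $q\ge1$ be an integer. By \eqref{eq:slices} and the maximal inequality, there is a compact set $E\subset I$ with $\Leb^k(I\setminus E)\le C\Lambda/q$ which avoids all exceptional null sets and on which $\mass(T_y)\le q$ and $\mu^*(y)\le q$. By \eqref{eq:equi} we can choose $q$, bounded by a polynomial in $\Lambda/\eps$, so that
\begin{equation}\label{eq:bad}
\int_{I\setminus E}|u_g|\,dy\le\frac\eps2\quad\text{for all $g\in\mathcal B$.}
\end{equation}
With $\lambda=4Cq$, inequality \eqref{eq:pointwise} yields
\begin{equation}\label{eq:lip}
|T_y(g)-T_{y'}(g)|\le\frac\lambda2|y-y'|\quad\text{for $y,y'\in E$ and $g\in\mathcal B$.}
\end{equation}

Put $b=kq^2+1$, and let $\rho$ be the largest reciprocal of an integer such that
\[
101\sqrt k\,b^3\lambda\rho\le\frac\eps2 .
\]
Partition $I$ into $\rho^{-k}$ Borel cubes $R$ of side length $\rho$. We claim that $(T_y)_{y\in E\cap R}$ is $\lambda$-coherent for each $R$. Let $y,y'\in E\cap R$ be distinct. It suffices to consider $t=\lambda|y-y'|$, because components at larger scales are unions of $t$-components. Let $W$ be a $t$-component of $\spt T_y\cup\spt T_{y'}$. Since $t\le1$, the function $g=\max\{t-d(\cdot,W),0\}$ belongs to $\mathcal B$. It equals $t$ on $W$ and vanishes on the other components. Hence \eqref{eq:lip} gives $|T_y(W)-T_{y'}(W)|\le1/2$. Both weights are integers, so they agree. This proves the claim.

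For each $R$ meeting $E$, apply Proposition~\ref{prop:selection} to $E\cap R$ and some $y_0\in E\cap R$. Replace the resulting sets $E_a$ by the disjoint Borel sets $E_a\setminus\bigcup_{a'<a}E_{a'}$, and restrict the maps $\sigma_{a,l}$ to them. Let $\sigma_i\colon A_i\to X$ enumerate all maps obtained in this way. Their number is at most $\rho^{-k}bq$ and their Lipschitz constants are at most $10^3\sqrt k\,b^4\lambda$. Both bounds are polynomial in $\Lambda/\eps$.

For $y\in E$ let $\nu_y=\sum_{i:\,y\in A_i}\delta_{\sigma_i(y)}$, so that $\nu=\int_E\nu_y\,dy$. Property (1) of the proposition says that $\nu_y\le\|T_y\|$. It follows that $\sigma_i(y)\in\spt T\cap\pi^{-1}(y)$ and, by \eqref{eq:slices}, that $\nu\le\|T\|$. Property (2), inequality \eqref{eq:lip} and the choice of $\rho$ give
\[
|T_y(g)|\le\int|g|\,d\nu_y+\frac\eps2\quad\text{for $y\in E$ and $g\in\mathcal B$.}
\]
Since $T(g,\pi)=\int_Iu_g\,dy$, the theorem follows by integrating over $E$ and adding \eqref{eq:bad}.
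\end{proof}

The map $\pi$ is $\sqrt k$-Lipschitz. Hence the $\sigma_i$ are uniformly bilipschitz, their images are Borel sets, and
\begin{equation}\label{eq:nuH}
\sigma_{i\#}(\Leb^k\on A_i)\le k^{k/2}\Haus^k .
\end{equation}

\subsection{Proofs of Theorems~\ref{thm:limit} and \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
After rescaling, we may assume that $\diam(\spt T_j)\le1$ and $\mass(T_j)+\mass(\partial T_j)\le\Lambda$ for some $\Lambda\ge1$. We may also assume that $\eps\le1$.

By \cite[Proposition 2.7]{AK}, the mass of $T$ is the supremum of the sums $\sum_\alpha|T(\mathbf 1_{B_\alpha},\pi^\alpha)|$ over finite families of disjoint Borel sets $B_\alpha$ and admissible maps $\pi^\alpha$. Approximate the $B_\alpha$ from inside by compact sets, and then approximate the indicator functions of these by Lipschitz functions. We obtain admissible maps $\pi^1,\dots,\pi^N$ and Lipschitz functions $g_1,\dots,g_N\colon X\to[0,1]$ with disjoint supports such that
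\[
\sum_\alpha|T(g_\alpha,\pi^\alpha)|>\mass(T)-\frac\eps3 .
\]
For large $j$ the same inequality holds with $T_j$ in place of $T$ on the left.

Let $H\ge1$ be a common Lipschitz constant of the $g_\alpha$. Apply Theorem~\ref{thm:sections} to $T_j$ and $\pi^\alpha$, with error $\eps/(3NH)$, and denote the resulting measure by $\nu_{j,\alpha}$. The measure $\nu_j=\sum_\alpha\nu_{j,\alpha}\on\spt g_\alpha$ satisfies $\nu_j\le\|T_j\|$. Since $g_\alpha/H\in\mathcal B$,
\[
\nu_j(X)\ge\sum_\alpha\int g_\alpha\,d\nu_{j,\alpha}\ge\sum_\alpha|T_j(g_\alpha,\pi^\alpha)|-\frac\eps3\ge\mass(T)-\frac{2\eps}3 .
\]
Moreover, there is $L_0$, independent of $j$, such that $\nu_j$ is concentrated on a union $F_j\subset\spt T_j$ of at most $L_0$ Borel sets which are $L_0$-bilipschitz to subsets of $\R^k$. By \eqref{eq:nuH} we may assume that $\nu_j\le L_0\Haus^k$.

Let $K_j$ be the set of points of $F_j$ at which $d\nu_j/d\|T_j\|\ge\eps/(3\Lambda)$. Then $K_j$ is a $(3\Lambda L_0/\eps)$-rectifiable part of $T_j$, and
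\[
\|T_j\|(K_j)\ge\nu_j(K_j)\ge\nu_j(X)-\frac\eps3\ge\mass(T)-\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement is invariant under scaling, so let $r=1$. If it fails for some $k,\Lambda,\eps$, then for every $j$ there is a current $T_j\in\bI_k(X_j)$ which satisfies the hypotheses but not the conclusion with $L=j$. By Theorem~\ref{thm:compact} we may pass to a subsequence and write $T_j=T+R_j+\partial V_j$ in a common space $Z$, with $\mass(R_j)+\mass(V_j)\to0$. Then $T_j$ converges weakly to $T$, and $T+R_j$ is a filling of $\partial T_j$.

Theorem~\ref{thm:limit}, applied with $\eps/2$, gives a fixed $L$ and $L$-rectifiable parts $K_j$ of $T_j$ such that
\[
\Fillvol_\infty(\partial T_j)\le\mass(T)+\mass(R_j)\le\|T_j\|(K_j)+\eps
\]
for all large $j$. This contradicts the choice of $T_j$.
\end{proof}

\section{Uniform rectifiability of quasiminimizers}\label{sec:qm}

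Throughout this section $k\ge2$, and we abbreviate $\mu=\|T\|$.

\subsection{Estimates in a single ball}

We begin with a standard lower density bound.

\begin{lemma}\label{lem:lower}
Let $T$ be $Q$-quasiminimizing in $U$. Suppose that $X$ has $(\EI_{k-1})$ or that $T$ is absolutely $Q$-quasiminimizing in $U$. Then $\mu(B(z,s))\ge c_0s^k$ whenever $z\in\spt T$ and $B(z,s)\subset U$. Here $c_0\in(0,1]$ depends only on $k$, $Q$ and, in the first case, the isoperimetric constant.
\end{lemma}

\begin{proof}
The function $f(t)=\mu(B(z,t))$ is positive and nondecreasing. By \eqref{eq:qm}, \eqref{eq:coarea} and the isoperimetric inequality in $X$ or in $\ell_\infty(X)$, we have $f\le QD\,(f')^{k/(k-1)}$ almost everywhere on $(0,s)$. Thus $(f^{1/k})'$ is bounded below by a positive constant, and the lemma follows by integration.
\end{proof}

It is important that the fraction in the next lemma does not depend on $m$.

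\begin{lemma}\label{lem:ball}
Let $T$ be absolutely $Q$-quasiminimizing in $U$. Suppose that $z\in\spt T$, $B(z,2s)\subset U$ and $\mu(B(z,2s))\le ms^k$. Then $T$ has an $L$-rectifiable part $K\subset B(z,2s)$, where $L=L(k,Q,m)$, such that
\[
\mu(K)\ge\frac1{2Q}\,\mu(B(z,s)).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:coarea} there is $t\in(s,2s)$ such that $T'=T\on B(z,t)$ is integral, $\mass(\partial T')\le ms^{k-1}$, and $\mass(T')\le Q\Fillvol_\infty(\partial T')$. Theorem~\ref{thm:main}, applied to $T'$ with $r=4s$, $\Lambda=5m$ and $\eps=c_0/(2Q\cdot4^k)$, gives $K$ with
\[
\mu(K)\ge\frac1Q\,\mu(B(z,s))-\frac{c_0s^k}{2Q}.
\]
Now use Lemma~\ref{lem:lower}.
\end{proof}

\subsection{Enlarging a rectifiable part}

\begin{proposition}\label{prop:enlarge}
Let $T$ be absolutely $Q$-quasiminimizing in $U=U(x,2)$, with $\mu(U)\le\Lambda$. Let $F\subset U$ be a compact, possibly empty, $L$-rectifiable part of $T$. Then $T$ has an $L'$-rectifiable part $F'\subset U\setminus F$ with
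\[
\mu(F')\ge\theta\,\mu(B(x,1)\setminus F).
\]
Here $L'=L'(k,Q,\Lambda,L)$, while $\theta>0$ depends only on $k$ and $Q$.
\end{proposition}

\begin{proof}
A constant will be called \emph{controlled} if it depends only on $k,Q,\Lambda,L$. Put $D=20^{k+1}$ and $A=(\spt T\cap B(x,1))\setminus F$. We may assume that $\mu(A)>0$.

\emph{Step 1: stopping radii.} Let $z\in A$. Call $t\in\{20^{-j}:j\ge2\}$ \emph{heavy} for $z$ if
\[
\mu(F\cap B(z,2t))\ge\frac1{4QD}\,\mu(B(z,20t)).
\]
Small radii are not heavy, since $F$ is closed and $z\in\spt T\setminus F$. Let $t(z)$ be the smallest heavy radius, and let $t(z)=20^{-2}$ if there is none. By \eqref{eq:growth} in the first case and $\mu(U)\le\Lambda$ in the second,
\begin{equation}\label{eq:stop}
\mu(B(z,20t(z)))\le m\,t(z)^k
\end{equation}
for a controlled constant $m\ge1$.

Let $s(z)$ be the largest number of the form $s=20^{-j}t(z)$, with $j\ge1$, for which
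\begin{equation}\label{eq:doubling}
\mu(B(z,20s))\le D\,\mu(B(z,s)).
\end{equation}
If \eqref{eq:doubling} fails for $j=1,\dots,n$, then Lemma~\ref{lem:lower} and \eqref{eq:stop} give $c_020^{-nk}\le mD^{-n}$, that is, $20^n\le m/c_0$. Hence $s(z)$ exists and
\begin{equation}\label{eq:st}
\delta\,t(z)\le s(z)\le\frac{t(z)}{20},\qquad\text{where }\delta=\frac{c_0}{20m}.
\end{equation}
The radius $s=s(z)$ is not heavy, so $\mu(F\cap B(z,2s))\le\mu(B(z,s))/(4Q)$. By \eqref{eq:stop} and \eqref{eq:st}, Lemma~\ref{lem:ball} applies with a controlled density bound. Removing $F$ from the set which it provides, we find an $L_1$-rectifiable part
\begin{equation}\label{eq:Kz}
K_z\subset B(z,2s)\setminus F\quad\text{with}\quad\mu(K_z)\ge\frac1{4Q}\,\mu(B(z,s)),
\end{equation}
where $L_1$ is controlled.

\emph{Step 2: separated balls.} Select points of $A$ greedily in order of decreasing $s(z)$. This gives points $z_i$, with $s_i=s(z_i)$, such that
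\begin{equation}\label{eq:sep}
d(z_i,z_j)\ge4(s_i+s_j)\quad\text{for $i\ne j$}
\end{equation}
and the balls $B(z_i,8s_i)$ cover $A$. The family is countable, since the disjoint balls $B(z_i,s_i)$ have positive masses $m_i$. By \eqref{eq:doubling} we can pass to a finite subfamily with $\sum m_i\ge\mu(A)/(2D)$. Put $t_i=t(z_i)$ and order the indices so that $t_1\ge t_2\ge\cdots$.

Call $i$ \emph{large} if $t_i=20^{-2}$, and \emph{small} otherwise. By \eqref{eq:st} and Lemma~\ref{lem:lower}, the number of large indices is controlled. If $i$ is small, then $t_i$ is heavy for $z_i$, so there is a point $p_i\in F\cap B(z_i,2t_i)$. Write $F$ as a union of at most $L$ sets $F_\alpha$ with $L$-bilipschitz embeddings $\varphi_\alpha\colon F_\alpha\to\R^k$. Choose $\alpha(i)$ with $p_i\in F_{\alpha(i)}$, and put $y_i=\varphi_{\alpha(i)}(p_i)$.

\emph{Step 3: coloring.} Two distinct small indices $i,j$ are \emph{neighbors} if
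\[
\alpha(i)=\alpha(j)\quad\text{and}\quad|y_i-y_j|<\frac{t_i+t_j}L .
\]
If $j>i$ is a neighbor of $i$, then $d(p_i,p_j)\le2t_i$ and $d(z_i,z_j)\le6t_i$. Thus $B(z_j,s_j)\subset B(z_i,20t_i)$. By \eqref{eq:stop}, the sum of $m_j$ over all such $j$ is at most $mt_i^k\le C_1m_i$, where $C_1=m/(c_0\delta^k)$.

Let $n_j$ be the number of neighbors $i<j$ of $j$, with $n_j=0$ if $j$ is large. Summing the last estimate over $i$ gives $\sum n_jm_j\le C_1\sum m_i$. Discard all $j$ with $n_j>2C_1$. The remaining indices satisfy $\sum m_i\ge\mu(A)/(4D)$. Let $F'$ be the union of the corresponding sets $K_{z_i}$, which are disjoint by \eqref{eq:sep}. By \eqref{eq:Kz},
\[
\mu(F')\ge\frac{\mu(A)}{16QD}.
\]
This is the required estimate, with $\theta=1/(16QD)$. Color the remaining small indices greedily with at most $2C_1+1$ colors, so that neighbors get different colors.

\emph{Step 4: joining the pieces.} Clearly $\mu\on F'\le L_1\Haus^k$. Let $J$ be a set of remaining small indices with the same color and the same value of $\alpha$. For each $i\in J$ let $P_i\subset K_{z_i}$ be a set which is $L_1$-bilipschitz to a subset of $\R^k$. To finish the proof it suffices to embed $\bigcup_{i\in J}P_i$ into $\R^k$ with controlled bilipschitz constant.

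Since $\diam P_i\le t_i$, we can scale the embedding of $P_i$ by $1/(2LL_1)$ and translate it so that its image lies in $B(y_i,t_i/(2L))$. Let $\psi$ be the union of these maps. It has controlled bilipschitz constant on each $P_i$. Now let $u\in P_i$ and $v\in P_j$ with $i\ne j$, and put $e=|y_i-y_j|$. Then $e\ge(t_i+t_j)/L$, so
\[
\frac e2\le|\psi(u)-\psi(v)|\le\frac{3e}2 .
\]
We have $d(u,p_i)\le3t_i$ and $d(v,p_j)\le3t_j$. Hence
\[
d(u,v)\le Le+3(t_i+t_j)\le4Le .
\]
Conversely, \eqref{eq:sep} and \eqref{eq:st} give $d(u,v)\ge2\delta(t_i+t_j)$, and therefore
\[
e\le L\bigl(d(u,v)+3(t_i+t_j)\bigr)\le L\Bigl(1+\frac2\delta\Bigr)d(u,v).
\]
Thus $\psi$ has controlled bilipschitz constant.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:qm} and Corollary~\ref{cor:UR}}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
In case (2), apply Theorem~\ref{thm:BWY} with $Z=\spt T\cap B(z,s)$ to the cycles in \eqref{eq:qm}. It shows that $T$ is absolutely $CQ$-quasiminimizing in $U(x,2r)$. We may therefore assume (1) and, by scaling, that $r=1$.

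Start with $F=\varnothing$. As long as $\mu(B(x,1)\setminus F)>\eps$, apply Proposition~\ref{prop:enlarge} and add to $F$ a compact subset of $F'$ of mass at least $\theta\eps/2$. Since $\theta$ is the same at every step, this process stops after at most $2\Lambda/(\theta\eps)$ steps. The final set $F$ is an $L$-rectifiable part with $L=L(k,Q,\Lambda,\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:UR}]
By Lemma~\ref{lem:lower} and \eqref{eq:upper},
\[
c_0s^k\le\mu(B(z,s))\le\Lambda s^k
\]
for all $z\in Z=\spt T\cap B(x,2r)$ and $0<s\le8r$. The usual packing and covering arguments show that $Z$ is doubling and that $\mu$ and $\Haus^k$ are comparable on $Z$, with constants depending only on $k,c_0,\Lambda$. The first assertion follows. Moreover, $Z$ has controlled Nagata dimension, so Theorem~\ref{thm:qm} applies with $\eps=c_0/2$. One of the resulting bilipschitz pieces has mass at least $c_0r^k/(2L)$ inside $B(x,r)$, and hence Hausdorff measure at least $c_0r^k/(2L^2)$ there.
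\end{proof}

The observation that two-sided density bounds make the results of \cite{BWY} available on the support of a minimizer also appears in Stadler's work \cite{Sta} on $\mathrm{CAT}(0)$ spaces.

\section{Lipschitz graphs in Banach spaces}\label{sec:graphs}

In this section we prove Theorem~\ref{thm:graphs}. We first detect the current with a Lipschitz map, then replace this map by a linear one, and finally apply Theorem~\ref{thm:sections}.

\begin{lemma}\label{lem:detect}
For all $k\ge2$ and $\Lambda,c>0$ there is $\eta>0$ with the following property. If $X$ is a Banach space and $T\in\bI_k(X)$ satisfies $\mass(\partial T)\le\Lambda$ and $\Fillvol_X(\partial T)\ge c$, then $|T(1,\pi)|\ge\eta$ for some admissible map $\pi\colon X\to\R^k$.
\end{lemma}

\begin{proof}
Otherwise there are Banach spaces $X_j$ and currents $T_j\in\bI_k(X_j)$ satisfying the hypotheses, with $|T_j(1,\pi)|\le1/j$ for all admissible $\pi$. View them as currents in the $\ell_\infty$-sum $Y$ of the $X_j$. By the definition of the boundary and multilinearity, the cycles $\partial T_j$ converge weakly to zero in $Y$. Theorem~\ref{thm:flat} gives $\Fillvol_Y(\partial T_j)\to0$. Since $X_j$ is a $1$-Lipschitz retract of $Y$, this contradicts $\Fillvol_{X_j}(\partial T_j)\ge c$.
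\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
We may assume that $r=1$. All constants below depend only on $k,Q,\Lambda$. By \eqref{eq:qm}, \eqref{eq:coarea} and Lemma~\ref{lem:lower}, there is $t\in(1/4,1/2)$ such that $T'=T\on B(x,t)$ is integral and
\[
\mass(\partial T')\le4\Lambda,\qquad\Fillvol_X(\partial T')\ge\frac{c_0}{4^kQ}.
\]
Lemma~\ref{lem:detect} gives $\eta\in(0,1]$ and an admissible $\pi$ with $|T'(1,\pi)|\ge\eta$. Put $\delta=\eta/(24k\Lambda)$.

By Lemma~\ref{lem:lower}, a maximal $\delta$-separated set $\mathcal N\subset\spt T'$ has bounded cardinality. Choose a norming functional of norm one for each difference of points of $\mathcal N$. These functionals are the coordinates of a linear $1$-Lipschitz map $f=(f_1,\dots,f_n)\colon X\to\ell_\infty^n$ which is isometric on $\mathcal N$, and $n$ is bounded.

By McShane's theorem there is an admissible map on $\ell_\infty^n$ whose composition with $f$ agrees with $\pi$ on $\mathcal N$. Mollifying it at scale $\delta$, we obtain a smooth admissible map $\Phi\colon\ell_\infty^n\to\R^k$ whose first and second derivatives are bounded in terms of $n$ and $\delta$, and for which $|\Phi_i\circ f-\pi_i|\le3\delta$ on $\spt T'$. Replacing the components one at a time and using the definition of the boundary, as in \cite[Proposition 5.1]{AK}, we get
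\[
|T'(1,\Phi\circ f)|\ge\eta-3k\delta\,\mass(\partial T')\ge\frac\eta2 .
\]
The chain rule (see \cite[Theorem 3.5]{AK} and \cite[Theorem 2.5]{Lang}) gives
\[
T'(1,\Phi\circ f)=\sum_{i_1<\dots<i_k}T'\bigl(J_{i_1\dots i_k}\circ f,f_{i_1},\dots,f_{i_k}\bigr),
\]
where the $J_{i_1\dots i_k}$ are the $k\times k$ minors of the derivative of $\Phi$. There are boundedly many of them, and they have bounded sup norms and Lipschitz constants. Hence there are $g\in\mathcal B$ and a linear admissible map $\ell=(f_{i_1},\dots,f_{i_k})$ such that $|T'(g,\ell)|\ge\eta'$, where $\eta'\in(0,1]$ is a constant.

Now apply Theorem~\ref{thm:sections} to $T'$ and $\ell$, with error $\eta'/2$. It gives at most $L$ sections $\sigma_i\colon A_i\to\spt T'$ of $\ell$, each $L$-Lipschitz, with $\sum_i\Leb^k(A_i)\ge\eta'/2$. Choose $i$ with $\Leb^k(A_i)\ge\eta'/(2L)$ and put $K=\sigma_i(A_i)$. Then $\ell$ is uniformly bilipschitz on $K$, and $\Haus^k(K)\ge k^{-k/2}\eta'/(2L)$ by \eqref{eq:nuH}. Enlarging $L$ completes the proof.
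\end{proof}

\end{document}
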